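# HETEROSKEDASTICITY-ROBUST ESTIMATION OF THE DISTRIBUTION OF MANY FIXED EFFECTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leave-out methods recover the variance of a large collection of fixed effects under heteroskedasticity of unknown form. We determine what else can be recovered. Iterating the leave-out construction gives an unbiased estimator of the $k$th moment whenever the effects stay identified after any $k-1$ observations are deleted. In well-conditioned designs it converges at the parametric rate, with only two moments required of the errors. For network data with a spectral gap we give matching upper and lower bounds. The $k$th moment is consistently estimable if and only if all but a vanishing share of the vertices are mutually $k$-edge-connected. With $q$ vertices of degrees $d_1,\ldots,d_q$, the minimax Wasserstein risk for the whole distribution is of order $q^{-1}\sum_j\{d_j^{-1}+(d_j\log q)^{-1/2}\}$.

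## 1 Introduction

Regressions with many fixed effects are often run for the sake of the effects themselves. The leading example is the distribution of firm wage premia in the model of Abowd, Kramarz and Margolis (1999). Most firms are linked to others by a handful of workers who change jobs. The estimated premia are therefore noisy and mutually dependent, and their empirical distribution is a distorted version of the true one.

For the variance this problem has been solved. Kline, Saggio and Sølvsten (2020) give an estimator that is unbiased under arbitrary heteroskedasticity and consistent on sparse networks. Methods for skewness, kurtosis or the distribution itself ask for more: a model for the errors, independent replicates of each effect, or a growing number of observations per effect. To our knowledge it has remained open which moments can be estimated on a sparse network when the error distributions are unrestricted, and how accurately the distribution can be recovered.

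This paper answers both questions. We first construct an unbiased estimator of the $k$th moment in a general linear model and show that it converges at the parametric rate. It does not split the sample. For networks with a spectral gap we then show that edge connectivity determines exactly which moments can be estimated. On a typical network in which each vertex has three edges, the skewness can be estimated at the parametric rate and the kurtosis cannot be estimated consistently. Finally, we find the minimax rate for the distribution, allowing degrees to differ across vertices.

The construction starts from the device that Jochmans (2022), building on Kline, Saggio and Sølvsten (2020), uses to obtain standard errors with many covariates. An error variance is estimated by multiplying a raw outcome by a leave-one-out residual, so that two independent fits are not needed. We apply the same step repeatedly, multiplying each raw outcome by a statistic from which it has been left out. Unbiasedness is immediate. The difficulty lies in the variance, because the weights at each stage depend nonlinearly on all earlier deletions.

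Section 2 gives the estimator and the results, and Section 3 compares them with earlier work. Sections 4 and 5 contain examples and a numerical illustration. Proofs are in the Appendix.

## 2 Estimation with many effects

### 2.1 Framework

We observe
$$
y_i=\mu_i+\varepsilon_i,\qquad \mu_i=w_i'\gamma,\qquad i=1,\ldots,n,
$$
where the $n\times q$ matrix $W$ with rows $w_i'$ is fixed and need not have full rank. The effects of interest are the entries of $\alpha:=A\gamma$, for a known $p\times q$ matrix $A$. The targets are their empirical distribution function $F$ and their moments
$$
\theta_k:=\frac1p\sum_{j=1}^p\alpha_j^k .
$$
We write $\|\cdot\|$ for the Euclidean and operator norms, and a superscript $+$ for the Moore–Penrose inverse. Put $G:=AW^+$ and $M:=I-WW^+$. The least-squares estimator of $\alpha$ is $\hat\alpha:=Gy$, and the residuals are $\hat u:=My$.

**Assumption 1 (Sampling).** *The errors are independent with mean zero. Further, $\mathbb E\varepsilon_i^2\le1$, $|\mu_i|\le1$ and $|\alpha_j|\le1$ for all $i$ and $j$.*

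Setting the bounds to one fixes the units. Each error has its own distribution, which may depend on the effects in any way.

**Assumption 2 (Identification).** *If $W\delta$ has fewer than $k$ nonzero entries, then $A\delta=0$.*

This says that $\alpha$ remains identified when any $k-1$ observations are deleted. Other parameters may lose identification.

**Assumption 3 (Design).** *For some $B\ge1$, $\|G\|\le B$ and $\|(M_{SS})^+\|\le B$ for every set $S$ of fewer than $k$ observations.*

The first bound allows the noise in each $\hat\alpha_j$ to be as large as the signal. For $k=2$ the second says that every leverage that is not equal to one is bounded away from one.

### 2.2 Moment estimation

For a set $S$ of fewer than $k$ observations, the least-squares weights that leave out $S$ are
$$
G^S:=G-G_{\cdot S}\,(M_{SS})^+M_{S\cdot},\qquad G^\emptyset:=G .
$$
Our estimator is $\hat\theta_k:=p^{-1}\sum_jT_{j,k}$, where
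$$
T_{j,k}:=\sum_{i_1}G_{ji_1}y_{i_1}\sum_{i_2}G^{\{i_1\}}_{ji_2}y_{i_2}\ \cdots\sum_{i_k}G^{\{i_1,\ldots,i_{k-1}\}}_{ji_k}y_{i_k}.
\tag{2.1}
$$
It is computable in polynomial time for fixed $k$. For $k=2$,
$$
T_{j,2}=\hat\alpha_j^2-\sum_{i:\,M_{ii}>0}G_{ji}^2\;y_i\,\frac{\hat u_i}{M_{ii}},
$$
and the term subtracted is the leave-out variance estimator described in the Introduction.

**Theorem 1 (Unbiasedness).** *Under Assumptions 1 and 2, $\mathbb E\,T_{j,k}=\alpha_j^k$ for all $j$. If Assumption 2 fails, then for some $j$ no statistic is unbiased for $\alpha_j^k$ throughout the model of Assumption 1. If, in addition, $k$ is even, none is unbiased for $\theta_k$.*

**Theorem 2 (Variance).** *Under Assumptions 1–3,*
$$
\mathbb E(\hat\theta_k-\theta_k)^2\le C/p,
$$
*where $C$ depends only on $k$ and $B$.*

No outcome appears twice in any product in (2.1). This is why two error moments suffice for every $k$.

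### 2.3 Network data

Now let the observations be the edges of a connected graph on $q$ vertices. Repeated edges are allowed and loops are not. If edge $i$ runs from $j'$ to $j$, then
$$
y_i=\gamma_j-\gamma_{j'}+\varepsilon_i,
$$
so $W$ is the incidence matrix. The effects are $\alpha_j:=\gamma_j-\bar\gamma$, with $\bar\gamma$ the average of the $\gamma_j$, and $p=q$. Let $d_j$ be the degree of vertex $j$. Let $\mathcal P$ be the model in which $|\gamma_j|\le\frac12$ and the errors are independent with mean zero and variance at most one.

**Assumption 4 (Connectivity).** *For some $\lambda\in(0,1]$ and all $x\in\mathbb R^q$,*
$$
\lambda\,\min_{c}\sum_jd_j(x_j-c)^2\le\|Wx\|^2 .
$$

Thus $\lambda$ is a lower bound on the spectral gap of the normalized Laplacian, the measure of connectivity used by Jochmans and Weidner (2019). Degrees may be small and very unequal.

Call two vertices *$k$-connected* if they cannot be separated by deleting fewer than $k$ edges. This is an equivalence relation. Let $\eta_k$ be the share of vertices outside its largest class.

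**Theorem 3 (Moments).** *Let Assumption 4 hold and let $k\ge2$. There are positive constants $c$ and $C$, depending only on $k$ and $\lambda$, such that*
$$
c\,\eta_k-\frac{C}{\sqrt q}\ \le\ \inf_{\hat\theta}\sup_{\mathcal P}\mathbb E|\hat\theta-\theta_k|\ \le\ C\Big(\eta_k+\frac1{\sqrt q}\Big).
$$

As $q\to\infty$ with $\lambda$ fixed, consistent estimation is therefore possible if and only if $\eta_k\to0$. The parametric rate is attainable if and only if $\eta_k=O(q^{-1/2})$. The upper bound comes from applying (2.1) to the largest class, using all edges of the network.

For the distribution we use the Wasserstein distance $\|\hat F-F\|_1:=\int|\hat F(t)-F(t)|\,dt$. Define
$$
\rho:=\frac1q\sum_{j=1}^q\Big(\frac1{d_j}+\frac1{\sqrt{d_j\log q}}\Big).
$$

**Theorem 4 (Distribution).** *Let Assumption 4 hold and suppose that $\rho\ge q^{-3/4}$. There are positive constants $c$, $C$ and $q_0$, depending only on $\lambda$, such that for $q\ge q_0$,*
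$$
c\,\rho\ \le\ \inf_{\hat F}\sup_{\mathcal P}\mathbb E\|\hat F-F\|_1\ \le\ C\rho .
$$

The condition on $\rho$ holds in every network without repeated edges. When degrees are at most of order $\log q$, the minimax risk is of the order of the reciprocal of their harmonic mean.

The empirical distribution of the $\hat\alpha_j$ does worse. With $\gamma=0$ and standard normal errors, $\operatorname{var}\hat\alpha_j\ge(1-1/q)^2/d_j$. Its risk is then at least a constant times $q^{-1}\sum_jd_j^{-1/2}$.

## 3 Connections to the literature

**Leave-out estimation.** Kline, Saggio and Sølvsten (2020) treat quadratic forms, and $\hat\theta_2$ is their estimator. Anatolyev and Sølvsten (2023) nest leave-out fits to estimate products of two error variances, which they need to studentize a quadratic form. Theirs is the closest precursor of (2.1). Kolesár, Min, Wang and Zhang (2026) extend inference on quadratic forms to clustered data. The targets in these papers are of degree two. Theorems 1 and 2 cover every degree, and Theorem 3 shows that no other method reaches further moments.

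**Distributions of fixed effects.** Jochmans and Weidner (2019) study least squares on networks, where consistency of plug-in moments requires growing degrees. Jochmans and Weidner (2024) correct the leading bias in the empirical distribution of independent estimates whose noise vanishes. Arellano and Bonhomme (2012) identify distributions in short panels under independence restrictions between effects and errors. Bonhomme, Lamadon and Manresa (2019) group firms into classes, and Bonhomme and Denis (2024) review methods built on normal models. We impose none of these restrictions, and our lower bounds quantify the cost of doing without them.

**Binomial mixtures.** It is classical that $d$ Bernoulli trials per unit identify $d$ moments of the success probabilities. For $q$ independent units, Tian, Kong and Valiant (2017) and Vinayak, Kong, Valiant and Kakade (2019) obtain the rates $1/d$ and $1/\sqrt{d\log q}$ for the distribution. Our lower bounds embed their experiment in the network, using in Theorem 4 the priors of Cai and Low (2011). The new content of Theorem 4 is mainly its upper bound. The same accuracy is attainable when only differences of effects are observed, the error distributions are unknown, and a vertex of high degree may be surrounded by vertices of low degree.

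**Techniques.** The converse in Theorem 1 uses the degree argument of Halmos (1946). Lemma 1 is a known bound (Bai and Silverstein 2010, Appendix A; Mingo and Speicher 2012), which we prove in the form needed. Theorem 4 requires moments of growing order, for which we replace (2.1) by an average over random edge-disjoint paths. Kline, Saggio and Sølvsten (2020) use pairs of such paths to construct standard errors. The passage from Chebyshev moments to a distribution follows Musco, Musco, Rosenblatt and Singh (2025).

## 4 Examples

**One-way model for panel data.** Suppose each effect is observed directly $T$ times. Assumption 2 holds when $T\ge k$. Then $T_{j,k}$ is the average of all products of $k$ distinct observations on unit $j$, which is the usual U-statistic.

**Mobility networks.** Let vertices be firms, and let each edge be the wage change of a different worker who moves between two firms. Consider a random $d$-regular network with fixed $d\ge3$. With probability approaching one it has a spectral gap and $\eta_d=0$ (see Bollobás 2001; Friedman 2008). Also, $\eta_{d+1}=1-1/q$. Hence the first $d$ moments are estimable at rate $q^{-1/2}$, and no higher moment is consistently estimable.

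Splitting the edges into $k$ connected spanning networks would require $k(q-1)\le dq/2$. Sample splitting can thus reach at most about half of the estimable moments.

**Linear model with increasing dimension.** Let the $w_i$ be independent $N(0,I/q)$ vectors, let $A=I$, and let $q/n\to\kappa\in(0,1)$. The smallest singular value of $W$ stays away from zero, and $M_{SS}-(1-\kappa)I$ vanishes uniformly over sets $S$ of fixed size. Assumptions 2 and 3 thus hold for every fixed $k$ with probability approaching one.

For bounded coefficients, $\max_i|\mu_i|=O_p(\sqrt{\log n})$. After rescaling, Theorem 2 gives a conditional variance of $O_p((\log n)^k/q)$. Splitting the sample into $k$ parts would require $\kappa\le1/k$.

## 5 Numerical illustration

The limit in Theorem 3 can be seen in an exact calculation. For each end $j$ of each edge $i$, draw $\xi_{ji}\in\{-\frac12,\frac12\}$ independently with mean $\gamma_j$, and set
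$$
y_i=\xi_{ji}-\xi_{j'i}.
\tag{5.1}
$$
These data belong to $\mathcal P$. Suppose every degree is three, and draw the effects independently from one of the following two distributions.

| Distribution of $\gamma_j$ | Variance | Kurtosis | Probabilities of 0, 1, 2, 3 positive draws at a vertex |
|---|---|---|---|
| $\pm\frac14$, each with probability $\frac12$ | $\frac1{16}$ | 1 | $\frac7{32},\frac9{32},\frac9{32},\frac7{32}$ |
| $\pm\frac12$, each with probability $\frac18$, otherwise $0$ | $\frac1{16}$ | 4 | $\frac7{32},\frac9{32},\frac9{32},\frac7{32}$ |

The data have the same distribution in both cases, however large the network. On a random network of degree four, by contrast, (2.1) recovers the kurtosis at the parametric rate.

## 6 Conclusion

Pairing raw outcomes with leave-out fits yields estimators of moments of any order. On networks with a spectral gap it reaches every moment that can be estimated consistently, and the accuracy attainable for the whole distribution is determined, up to constants, by the degrees.

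The results concern rates of estimation. We have not derived limit distributions or standard errors. The constants deteriorate as the spectral gap closes, and the estimator used to prove Theorem 4 was not designed for fast computation.

## Appendix

### A Proof of Theorem 1

Assumption 2 gives $\ker W\subseteq\ker A$, so $GW=A$. Since $M\mu=0$, we have $G^S\mu=\alpha$.

Let $|S|<k$. The columns of $G^S$ in $S$ equal $G_{\cdot S}$ times the projection on $\ker M_{SS}$. A vector in this kernel, padded with zeros, is annihilated by $M$. It thus equals $W\delta$ for some $\delta$ and has fewer than $k$ nonzero entries, so $GW\delta=A\delta=0$. Hence
$$
G^S_{ji}=0\qquad(i\in S).
\tag{A.1}
$$
Only distinct indices therefore contribute to (2.1), and its expectation is obtained by replacing $y$ with $\mu$. Summing over $i_k$, then $i_{k-1}$, and so on gives $\alpha_j^k$.

Conversely, suppose $W\delta$ has fewer than $k$ nonzero entries and $A\delta\ne0$. For small $t$, take $\gamma=t\delta$ and independent $y_i\in\{-1,1\}$ with means $\mu_i$. The expectation of any statistic is affine in each $\mu_i$, so it is a polynomial in $t$ of degree less than $k$. But some $\alpha_j^k$ is a nonzero multiple of $t^k$, and so is $\theta_k$ when $k$ is even. ∎

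### B Proof of Theorem 2

A *diagram* is a finite loopless multigraph with the following data. Each node has a finite index set and a weight function on it of modulus at most one. Each link has a complex matrix indexed by the index sets of its ends.

**Lemma 1.** *In a connected diagram without bridges, fix the index of one node. The sum, over all other indices, of the product of all weights and matrix entries is bounded in modulus by the product of the operator norms of the matrices.*

*Proof.* First suppose the diagram has no cut node. Let $s$ be the fixed node, and choose a link from $s$ to a node $t$. The nodes can be ordered with $s$ first and $t$ last so that every other node has an earlier and a later neighbor (Lempel, Even and Cederbaum 1967). Direct the chosen link from $t$ to a copy of $s$ placed at the end, and direct all other links forward. Every node other than $s$ now has an incoming and an outgoing link.

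Start from the tensor product of the basis vectors of the fixed index on the links leaving $s$, and pass through the nodes in order. At each node apply the matrices of its incoming links. Then apply the map that sends $e_i^{\otimes\mathrm{in}}$ to the weight of $i$ times $e_i^{\otimes\mathrm{out}}$, and all other basis tensors to zero. This map has norm at most one. The required sum is one coordinate of the final vector, which proves the bound.

In general, sum out the blocks of the diagram one at a time, starting with those farthest from $s$. By the case just treated, each block multiplies the weight of its cut node by a function bounded by the product of that block's norms. ∎

**Step 1: Reduction.** Write $p\hat\theta_k=\sum\tau(i_1,\ldots,i_k)\,y_{i_1}\cdots y_{i_k}$, with the coefficients given by (2.1). For nonempty $J\subseteq\{1,\ldots,k\}$, let
$$
\tau_J(i_J):=\sum_{i_l:\,l\notin J}\tau(i_1,\ldots,i_k)\prod_{l\notin J}\mu_{i_l}.
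$$
Then $p(\hat\theta_k-\theta_k)=\sum_J\sum_{i_J}\tau_J(i_J)\prod_{l\in J}\varepsilon_{i_l}$. The array $\tau_J$ vanishes when an index is repeated, so the term for $J$ has second moment at most $|J|!\sum\tau_J^2$. It suffices to prove that $\sum\tau_J^2\le Cp$.

**Step 2: Expansion.** Fix a smooth, compactly supported function $\varphi$ with $\varphi(0)=0$ and $\varphi(t)=1/t$ on $[1/B,1]$. Applied to symmetric matrices through their eigenvalues, it is a smooth function of the entries, and $(M_{SS})^+=\varphi(M_{SS})$ for $|S|<k$.

Let $Z:=(M_{i_ai_b})_{a,b\le k}$, and let $Z_{<l}$ be its leading block of order $l-1$. Then
$$
\tau(i_1,\ldots,i_k)=\sum_j\prod_{l=1}^k\Big\{G_{ji_l}-\sum_{a,b<l}G_{ji_a}\,\varphi(Z_{<l})_{ab}\,M_{i_bi_l}\Big\}.
$$
This also holds when indices repeat, because the factor at the first repetition is zero by (A.1).

Multiply out the product. In each resulting term a position $l$ is either *plain*, contributing $G_{ji_l}$, or *corrected*, contributing the summand for one pair $(a_l,b_l)$. Put
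$$
\Psi(Z):=\prod_{l\text{ corrected}}\varphi(Z_{<l})_{a_lb_l}.
$$
For a set $H$ of unordered pairs of distinct positions, let $Z^H$ be $Z$ with all off-diagonal entries outside $H$ set to zero. By inclusion–exclusion, $\Psi=\sum_H\Psi_H$, where
$$
\Psi_H(Z):=\sum_{H'\subseteq H}(-1)^{|H\setminus H'|}\Psi(Z^{H'}).
$$

Multiplying $\Psi$ by a smooth cutoff and extending it periodically gives a Fourier series that is valid when all entries lie in $[-1,1]$. Its coefficients $c_\omega$ decay faster than any power, with constants that depend only on $k$ and $B$. Consequently,
$$
\Psi_H(Z)=\sum_\omega c_\omega\prod_ae^{\mathrm i\omega_{aa}Z_{aa}}\prod_{\{a,b\}\in H}\big(e^{\mathrm i\omega_{ab}Z_{ab}}-1\big).
\tag{B.1}
$$
The $n\times n$ matrix with entries $e^{\mathrm itM_{ii'}}-1$ differs from $\mathrm itM$ by entries of modulus at most $t^2M_{ii'}^2/2$. Because $\sum_{i'}M_{ii'}^2\le1$, its operator norm is at most $|t|+t^2/2$.

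The number of terms and sets $H$ depends only on $k$, so fix one of each. Form a diagram with node $0$ carrying the index $j$ and node $l$ carrying $i_l$. It has three kinds of links:

- a *parent link* for each $l$, going to $0$ with matrix $G$ if $l$ is plain, and to $b_l$ with matrix $M$ if $l$ is corrected;
- an *extra link* between $0$ and $a_l$, with matrix $G$, for each corrected $l$;
- a link for each pair in $H$.

The parent links make the diagram connected.

**Step 3: Bridges.** Suppose a nonempty set $Q\subseteq\{1,\ldots,k\}$ is joined to the remaining nodes by exactly one link. That link must be the parent link of $\min Q$. No pair in $H$ then leaves $Q$. So every $Z^{H'}$ with $H'\subseteq H$ is block diagonal with respect to $Q$ and its complement, and so is $\varphi$ of each of its leading blocks.

Suppose $Q$ has an element $l>\min Q$. Its parent link lies within $Q$, so $l$ is corrected and $b_l\in Q$. Also $a_l\notin Q$, since otherwise its extra link would leave $Q$. The factor $\varphi(Z^{H'}_{<l})_{a_lb_l}$ is then zero for every $H'\subseteq H$, and $\Psi_H=0$.

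Suppose instead that $Q=\{l\}$. No $a_{l'}$ or $b_{l'}$ equals $l$, so by the block structure $\Psi_H$ does not depend on $i_l$, and we may set $Z_{ll}=0$ in (B.1). If $l\notin J$, summing over $i_l$ produces either an entry of $M\mu=0$ or $(G\mu)_j=\alpha_j$. In the second case we delete node $l$ and absorb $\alpha_j$ into the weight of node $0$.

Thus either the term vanishes or, after these deletions, every bridge separates node $0$ from some node in $J$.

**Step 4: The bound.** Fix $\omega$ in (B.1). The diagonal exponentials and the remaining $\mu_{i_l}$ are node weights of modulus at most one. The sum of squared moduli of the resulting array in $i_J$ is the sum over a doubled diagram, obtained by gluing the diagram to its complex conjugate along $J$.

Add a node with a single index value, and join it to both copies of node $0$ by the vector of $p$ ones. This leaves the sum unchanged, and each new link has norm $\sqrt p$.

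The enlarged diagram has no bridge. The new links lie on a cycle because $J$ is nonempty. A bridge of one copy is bypassed by passing through a node of $J$ on its far side, the other copy, and the new node. Lemma 1, with the new node fixed, bounds the sum by
$$
p\,B^{2k}\prod_{\{a,b\}\in H}\big(|\omega_{ab}|+\omega_{ab}^2/2\big)^2 .
$$
Take square roots and sum against $|c_\omega|$, and then over terms and sets $H$. This gives $(\sum\tau_J^2)^{1/2}\le C\sqrt p$. ∎

### C Proof of Theorem 3

We use two consequences of Assumption 4. First, by Cauchy–Schwarz, the least-squares weights of a contrast $g'\gamma$ with $\sum_jg_j=0$ satisfy
$$
\|(W^+)'g\|^2\le\lambda^{-1}\sum_jg_j^2/d_j .
\tag{C.1}
$$
Second, let $\partial U$ be the set of edges leaving a vertex set $U$, and let $\operatorname{vol}U:=\sum_{j\in U}d_j$. Taking $x$ to be the indicator of $U$ gives
$$
|\partial U|\ge\tfrac\lambda2\min(\operatorname{vol}U,\operatorname{vol}U^c).
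\tag{C.2}
$$

**Lemma 2.** *If $|S|<k$, then $\|(M_{SS})^+\|\le(1+4k^{3/2}/\lambda)^2$.*

*Proof.* Delete the edges in $S$. A nonempty proper subset of a remaining component keeps at least one boundary edge and loses at most $k-1$. It thus keeps at least a fraction $1/k$ of them. By (C.2), every component with more than one vertex has conductance at least $\lambda/(2k)$.

By Cheeger's inequality (Chung 1997), the normalized spectral gap is at least half the squared conductance. So for each $x$ there is an $\bar x$, constant on components, with
$$
\|x-\bar x\|^2\le8k^2\lambda^{-2}\|(Wx)_{S^c}\|^2 .
$$

Let $b$ be supported on $S$ and orthogonal to $\ker M_{SS}$. Write $Mb=b-Wx$, so that $\|(Wx)_{S^c}\|\le\|Mb\|$. The vector $W\bar x$ is supported on $S$ and annihilated by $M$, so it is orthogonal to $b$. Therefore
$$
\|b\|\le\|(b-W\bar x)_S\|\le\|Mb\|+\sqrt{2k}\,\|x-\bar x\|\le(1+4k^{3/2}/\lambda)\|Mb\|.
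$$
Since $\|Mb\|^2=b_S'M_{SS}b_S$, the claim follows. ∎

**Upper bound.** Let $V$ be the largest class and $\bar\gamma_V$ its average effect. We may assume $|V|\ge q/2$, since otherwise the estimator $0$ suffices.

Apply Theorem 2 to the effects $\gamma_j-\bar\gamma_V$, $j\in V$. Assumption 2 holds because $\delta$ is constant on $V$ whenever $W\delta$ has fewer than $k$ nonzero entries. Assumption 4 gives $\|G\|\le\lambda^{-1/2}$, and Lemma 2 gives the rest of Assumption 3. The moments $\theta_t^V$ of these effects are thus estimated with mean squared error at most $C/q$ for $t\le k$. By (C.1), so is $s:=\bar\gamma_V-\bar\gamma$. Now
$$
\theta_k=\frac{|V|}q\sum_{t=0}^k\binom kt s^{k-t}\theta_t^V+\frac1q\sum_{j\notin V}\alpha_j^k .
$$
Truncate the estimates to $[-1,1]$ and insert them in the first term. Drop the second term, which is at most $\eta_k$ in modulus.

**Lower bound.** We use the standard two-prior inequality. Suppose two priors induce distributions of the data at total variation distance $\mathrm{TV}$. Suppose also that under them a target has mean absolute deviation at most $\epsilon$ from constants $\psi_+$ and $\psi_-$, respectively. Then the minimax absolute error is at least
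$$
\tfrac12|\psi_+-\psi_-|(1-\mathrm{TV})-\epsilon .
\tag{C.3}
$$

Call a connected vertex set $U$ a *pocket* if $|\partial U|<k$ and $\operatorname{vol}U\le2k/\lambda$. If two vertices are not $k$-connected, a cut with fewer than $k$ edges separates them. By (C.2), the one on the side of smaller volume lies in a pocket. The vertices in no pocket therefore belong to a single class, and at least $\eta_kq$ vertices lie in pockets.

Choose a maximal family of disjoint pockets, covering $N$ vertices in all. Every pocket meets this family. Pockets are connected, and their sizes and vertex degrees are at most $2k/\lambda$. Hence $N\ge c\,\eta_kq$.

Give all vertices in a chosen pocket a common effect, drawn independently across pockets from one of the densities $\nu_\pm(t)=1\pm P_k(2t)$ on $[-\frac12,\frac12]$. Here $P_k$ is the Legendre polynomial. Set all other effects to zero. The two densities have mean zero, agree in their first $k-1$ moments, and differ in the $k$th.

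Put $y_i=0$ on edges within a chosen pocket, and generate all other edges by (5.1). The likelihood is a polynomial of degree less than $k$ in each pocket's effect, so $\mathrm{TV}=0$. Under each prior, $\theta_k$ is within $Cq^{-1/2}$, in mean absolute deviation, of $(N/q)\int t^k\nu_\pm(t)\,dt$. Apply (C.3). ∎

### D Proof of Theorem 4

Constants in this section depend only on $\lambda$. Let $h_m(z):=\cos(m\arccos(z/2))$ be the Chebyshev polynomials on $[-2,2]$.

**Lemma 3.** *Let $V$ be a set of $v$ vertices, each of degree at least $d$, and let $r:=\lfloor\lambda d/16\rfloor$. For $1\le m\le r$, the quantity $v^{-1}\sum_{j\in V}h_m(\gamma_j-\bar\gamma_V)$ has an unbiased estimator with variance at most*
$$
C\,m^2e^{Cm^2/r}\,\frac{(\log q)^2}{dv}.
$$

*Proof.* **Step 1: Disjoint paths.** For $j,u\in V$, let $f^{ju}:=(W^+)'(e_j-e_u)$. By (C.1),
$$
\|f^{ju}\|^2\le\frac2{\lambda d}\le\frac1{8r}.
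$$
The vector $f^{ju}$ is a unit flow between $j$ and $u$. It lies in the range of $W$, so it has no directed cycle. It is therefore the mean of a random path between $j$ and $u$ that uses edge $i$ with probability $|f_i^{ju}|$. For $u=j$ the path is empty.

Given $j$ and endpoints $u_1,\ldots,u_r$, draw such paths independently. By Cauchy–Schwarz, any two share an edge with probability at most $1/(8r)$.

We use the local lemma in the form given by Haeupler, Saha and Srinivasan (2011). Consider bad events determined by independent variables. Suppose each shares variables with at most $D$ others and has probability at most $x(1-x)^D$, where $0<x<1$. Then with positive probability none occurs. Moreover, conditioning on this multiplies the probability of any event by at most $(1-x)^{-N}$, where $N$ counts the bad events with which it shares variables.

Take $D=2r$ and $x=1/(4r)$, so that $x(1-x)^D\ge1/(8r)$. We may thus condition the paths to be edge-disjoint. Doing so multiplies the expectation of a nonnegative function of $t$ of the paths by at most $(1-x)^{-tr}\le2^t$.

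**Step 2: The estimator.** Let $Y_l$ be the signed sum of the outcomes along path $l$. Then $Y_l=a_l+\zeta_l$, where $a_l:=\gamma_j-\gamma_{u_l}$. Given disjoint paths, the $\zeta_l$ are independent with mean zero.

Let $\tilde h$ be the symmetric polynomial in $r$ variables that is affine in each and satisfies $\tilde h(z,\ldots,z)=h_m(z)$. Let $\hat h_j$ be the average of $\tilde h(Y_1,\ldots,Y_r)$, taken first over the conditioned paths and then over independent uniform endpoints in $V$. Because $\tilde h$ is affine in each variable, $\mathbb E\hat h_j=h_m(z_j)$, where $z_j:=\gamma_j-\bar\gamma_V$. The estimator is $v^{-1}\sum_{j\in V}\hat h_j$.

**Step 3: Derivatives.** For $|z|\le1$ and $1\le t\le m$, apply Cauchy's estimate on the disc of radius $t/(2m)$ around $z$. The derivative of $\arccos(\cdot/2)$ has modulus at most one on this disc, so $|h_m|\le e^{t/2}$ there. This gives $|h_m^{(t)}(z)|\le(4m)^t$, which also holds trivially for $t>m$.

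For a set $J$ of $t\ge1$ arguments, it follows that
$$
|\partial_J\tilde h(z,\ldots,z)|=\frac{|h_m^{(t)}(z)|}{r(r-1)\cdots(r-t+1)}\le\beta^t,\qquad\beta:=\frac{4em}r .
$$
Under the random choice of endpoints, the $a_l$ are independent with mean $z_j$ and variance at most one. Expanding around $z_j$ gives
$$
\mathbb E_u\{\partial_J\tilde h(a)\}^2\le\sum_{s\ge0}\binom{r-t}s\beta^{2(t+s)}\le\beta^{2t}e^{r\beta^2}.
\tag{D.1}
$$

**Step 4: Covariances.** We have $\tilde h(Y)=\sum_J\partial_J\tilde h(a)\prod_{l\in J}\zeta_l$. Take a second, independently drawn system of paths from $j'$, marked by primes.

Paths within a system are disjoint. So the expectation over the errors of $\prod_{J}\zeta_l\prod_{J'}\zeta'_l$ is zero unless $|J|=|J'|$. In that case it equals the sum, over bijections $\sigma:J\to J'$, of $\prod_l\operatorname{cov}(\zeta_l,\zeta'_{\sigma(l)})$. Each covariance is bounded in modulus by the number of edges that the two paths share. Define
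$$
\bar f^{\,j}_i:=\frac1v\sum_{u\in V}|f^{ju}_i|,\qquad \pi_{jj'}:=\sum_i\bar f^{\,j}_i\bar f^{\,j'}_i\le\frac1{8r}.
$$

Apply the bound of Step 1 to each system and average over the endpoints. The factor $\partial_J\tilde h(a)$ involves only the endpoints outside $J$, so the average factorizes. With (D.1),
$$
|\operatorname{cov}(\hat h_j,\hat h_{j'})|\le e^{r\beta^2}\sum_{t\ge1}\binom rt^2t!\,(4\beta^2\pi_{jj'})^t\le4r^2\beta^2e^{3r\beta^2/2}\,\pi_{jj'} .
$$
The average of $\pi_{jj'}$ over $j,j'\in V$ is $\|\bar f\|^2$, where $\bar f:=v^{-1}\sum_j\bar f^{\,j}$. It remains to show that $\|\bar f\|\le C\log q/\sqrt{dv}$.

**Step 5: Average overlap.** Let $\Delta:=\operatorname{diag}(d_j)$ and $R:=I-\frac12\Delta^{-1/2}W'W\Delta^{-1/2}$. The matrix $R$ has nonnegative entries and eigenvalues in $[0,1]$. All but the largest eigenvalue are at most $1-\lambda/2$, and
$$
f^{ju}=\tfrac12\sum_{t\ge0}W\Delta^{-1/2}R^t\Delta^{-1/2}(e_j-e_u).
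$$
Let $|W|$ be the entrywise modulus of $W$, so that $\||W|\Delta^{-1/2}\|\le\sqrt2$.

Averaged over $j,u\in V$, the entrywise modulus of term $t$ is at most $|W|\Delta^{-1/2}R^t\Delta^{-1/2}1_V/v$. This vector has norm at most $\sqrt{2/(dv)}$. Use this bound for $t<\lceil\lambda^{-1}\log q\rceil$. For every $j$ and $u$, the remaining terms have total norm at most $2/(\lambda\sqrt{dq})$. The bound on $\|\bar f\|$ follows. ∎

**Upper bound.** For distribution functions $F_1$ and $F_2$ on $[-2,2]$ and $K\ge1$,
$$
\|F_1-F_2\|_1\le\frac CK+C\Big\{\sum_{m=1}^Km^{-2}\Big(\int h_m\,d(F_1-F_2)\Big)^2\Big\}^{1/2}.
\tag{D.2}
$$
To see this, let $g$ be 1-Lipschitz. By Parseval's identity, the cosine coefficients $g_m$ of $g(2\cos\vartheta)$ satisfy $\sum m^2g_m^2\le C$. Convolution with Jackson's kernel gives an approximation of degree at most $K$ with uniform error $C/K$, and increases no coefficient in modulus. Cauchy–Schwarz and Kantorovich duality then give (D.2).

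Group the vertices by the dyadic interval $[d,2d)$ that contains $\min(d_j,q^2)$. There are $O(\log q)$ groups. Writing $v$ for the size of a group,
$$
\sum_{\text{groups}}\frac vq\Big(\frac1d+\frac1{\sqrt{d\log q}}\Big)\le C\rho .
\tag{D.3}
$$
For groups with $d<16/\lambda$, use a point mass at zero. Its error is at most $1\le C/d$.

For any other group $V$, let $F_V$ be the distribution of its centered effects $\gamma_j-\bar\gamma_V$, and let
$$
K:=\min\big(r,\lceil c_0\sqrt{d\log q}\,\rceil\big).
$$
Choose $c_0$ so small that the exponential in Lemma 3 is at most $Cq^{1/10}$ for $m\le K$. Let $\hat F_V$ be a distribution on $[-2,2]$ whose first $K$ Chebyshev moments are closest to their estimates in the weighted norm of (D.2). Lemma 3 gives
$$
\frac vq\,\mathbb E\|\hat F_V-F_V\|_1\le\frac{Cv}{qK}+Cq^{1/20}\,\frac{\log q}q\sqrt{\frac{vK}d}.
$$
By (D.3), the first terms sum to at most $C\rho$. It also gives $vK/d\le Cq\rho\log q$, so the second terms sum to at most $Cq^{1/20}(\log q)^{5/2}\sqrt{\rho/q}$.

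Shift each $\hat F_V$ by the least-squares estimate of $\bar\gamma_V-\bar\gamma$. By (C.1), this estimate has variance at most $C\{1/(dv)+\rho/q\}$. Weighted by $v/q$, the shifts add at most $C\sqrt{\rho/q}\,\log q$ in total.

Finally, mix the group estimates with weights $v/q$. Since $\sqrt{\rho/q}\le\rho\,q^{-1/8}$, the risk is at most $C\rho$.

**Lower bound.** For each even $K\ge2$ there are symmetric distributions $\nu_K^\pm$ on $[-1,1]$ that agree in their first $K$ moments and satisfy
$$
\int|t|\,d(\nu_K^+-\nu_K^-)\ge c/K .
$$
This is Lemma 1 of Cai and Low (2011), combined with Bernstein's theorem that the best uniform approximation of $|t|$ by polynomials of degree $K$ has error of order $1/K$.

Let $K_j$ be the least even integer not below $\min(d_j,2\log q)$, and let $b_j:=\frac1{10}\min(1,\sqrt{K_j/d_j})$. Then $b_j/K_j$ is of the same order as $d_j^{-1}+(d_j\log q)^{-1/2}$. Draw $\gamma_j/b_j$ independently from $\nu_{K_j}^+$ under one prior and from $\nu_{K_j}^-$ under the other. Generate the data by (5.1).

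Relative to fair coin flips, the draws at vertex $j$ have density $\mathbb E\prod_i(1+4\gamma_j\xi_{ji})$, where the expectation is over the prior. If $K_j\ge d_j$, the two densities coincide. Otherwise $K_j\ge2\log q$, and their squared $L^2$ distance is at most
$$
4\sum_{t>K_j}\binom{d_j}t(2b_j)^{2t}\le4\sum_{t>K_j}(e/25)^t\le e^{-2K_j}\le q^{-4}.
$$
Summing the total variation distances over the vertices gives $\mathrm{TV}\le1/q$.

The functional $\psi:=q^{-1}\sum_j|\alpha_j|$ is 1-Lipschitz in $F$. Let $\psi_\pm$ be the prior means of $q^{-1}\sum_j|\gamma_j|$. Then $\psi_+-\psi_-\ge c\rho$. Under each prior,
$$
\mathbb E|\psi-\psi_\pm|\le\frac2q\Big(\sum_jb_j^2\Big)^{1/2}\le C\sqrt{\frac{\rho\log q}q}\le C\rho\,q^{-1/8}\sqrt{\log q},
$$
where we used $\sum_jb_j^2\le\sum_jb_j\le Cq\rho\log q$. For large $q$, (C.3) gives the lower bound. ∎
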